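\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\ot}{\mathbin{\widehat\otimes}}

\begin{document}
\title[Residually finite groups satisfying a law]{On the subgroups of finite index in a residually finite group satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $G$ be an infinite, finitely generated, residually finite group satisfying a nontrivial law. We show that some subgroup of finite index in $G$ maps onto $\mathbb Z$. Thus no infinite residually finite group with Kazhdan's property (T) satisfies a law. A version for finite groups shows that the groups satisfying a given law contain no family of expanders. We also prove that a just infinite pro-$p$ group either is virtually abelian or has a non-abelian free subgroup.
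\end{abstract}
\maketitle

\section{Introduction}

Let $w$ be a nontrivial element of a free group. A group $G$ satisfies the law $w$ if all values of $w$ in $G$ are trivial. For a finitely generated residually finite group certain laws are known to be very restrictive. The law $x^n$ makes the group finite, by Zelmanov's solution of the restricted Burnside problem \cite{ze1,ze2}, and a large class of laws make it virtually nilpotent \cite{bm}. Much less is known about an arbitrary law. Wilson and Zelmanov \cite{wz} showed that a law gives rise to a polynomial identity in the associated Lie algebra, and this led to the following result.

\begin{theorem}[Zelmanov \cite{ze3}]\label{zel} A finitely generated, periodic, residually-$p$ group that satisfies a law is finite.
\end{theorem}

Periodicity is used there to supply ad-nilpotent elements. Without it the polynomial identity does not suffice, as one sees from the congruence subgroups of $SL_2(\Fp[[t]])$. Moreover, de Cornulier and Mann \cite{cm} constructed finitely generated residually-$p$ groups that satisfy a law and are not virtually soluble. They asked whether a residually finite group satisfying a law must be amenable. Their question contains the following problem, which to our knowledge has been open even for residually-$p$ groups: \emph{can an infinite residually finite group with Kazhdan's property \textup{(T)} satisfy a law?} Recall that a group with property (T) is finitely generated and that its subgroups of finite index have finite abelianizations. Hence our first theorem gives a negative answer.

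\begin{theorem}\label{main1} Let $G$ be an infinite, finitely generated, residually finite group satisfying a law. Then some subgroup of finite index in $G$ has an infinite cyclic quotient.
\end{theorem}

In particular, ``residually-$p$'' can be replaced by ``residually finite'' in Theorem \ref{zel}. The corresponding statement about finite groups extends the restricted Burnside theorem from $x^n$ to all laws.

\begin{theorem}\label{main2} Let $f\colon\mathbb N\to\mathbb N$ be a function and $G$ a finite $d$-generated group satisfying the law $w$. Suppose that $|H/H'|\le f(|G:H|)$ for every subgroup $H$ of $G$. Then the order of $G$ is bounded in terms of $d$, $f$ and $w$ only.
\end{theorem}

Lubotzky and Weiss \cite{lw} showed that such a function $f$ exists for any family of finite groups having expanding Cayley graphs of bounded valency. They also showed that the groups in such a family cannot be soluble of bounded derived length. By Theorem \ref{main2} they cannot have any law in common.

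Both theorems will be deduced from a result in which no law is assumed. A profinite group is called FAb if each of its open subgroups has finite abelianization.

\begin{theorem}\label{main3} An infinite finitely generated prosoluble FAb group has a non-abelian free subgroup.
\end{theorem}

An infinite profinite group is just infinite if its nontrivial closed normal subgroups are open. Just infinite pro-$p$ groups are finitely generated, and they are FAb unless they are virtually abelian. So \emph{a just infinite pro-$p$ group either is virtually abelian or has a non-abelian free subgroup}. This was known for linear groups \cite{tits,bg}, for branch groups \cite{wi,ab} and for particular groups such as the Nottingham group \cite{sz}.

We apply a theorem of Lazard, as used by Romano and Shumyatsky \cite{rs} to bound the exponent of a finite group with automorphisms. The problem is reduced to $p$-groups, the Lie algebra $L_p(G)$ is shown to be nilpotent, and Lazard's theorem then provides a powerful subgroup, where the problem is easy. In \cite{rs} nilpotency comes from a criterion involving ad-nilpotent fixed points. We have no ad-nilpotent elements to start from, and our criterion, Proposition \ref{crit}, concerns the completed group algebra instead. Zelmanov's theorems are not used. The classification of finite simple groups is needed only in Section 5.

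The amenability question of \cite{cm} is not answered here. It would also be interesting to know what can be proved when laws are replaced by pro-$p$ identities.

Subgroups, ideals and submodules of profinite objects are understood to be closed, generation is topological, and homomorphisms are continuous. The one exception is that free subgroups are abstract subgroups.

\section{A criterion of independence for group algebras}

Let $F$ be the free group on $x_1,x_2$ and $G$ a profinite group. A word $u\in F$ defines a continuous map $z\mapsto u(z)$ from $G^2=G\times G$ to $G$. We call $u$ \emph{nowhere constant} if this map is not constant on any non-empty open set. If $G$ has no non-abelian free subgroups, then $G^2$ is covered by the countably many closed sets $\{z: u(z)=1\}$ with $u\neq1$. By Baire's theorem, some nontrivial word then takes the value 1 on a non-empty open set.

Let $H$ be a finitely generated pro-$p$ group. We write $\Lambda_H=\Fp[[H]]$ and denote the augmentation ideal by $\m$. The powers of $\m$ are finitely generated on either side and form a base of neighbourhoods of 0. By an $H$-bimodule we mean a profinite $\Lambda_H$-bimodule. Its submodules and homomorphisms are required to respect both actions.

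An $H$-bimodule $M$ will be called \emph{admissible} if it is finitely generated both as a left module and as a right module. By Nakayama's lemma this means that $M/\m M$ and $M/M\m$ are finite. In that case each of the chains $\m^kM$ and $M\m^k$ is a base of neighbourhoods of 0. Quotients, open submodules and finite direct sums of admissible bimodules are admissible.

An infinite bimodule is \emph{just infinite} if all its nonzero submodules are open. Every infinite admissible bimodule $M$ has a just infinite quotient. Indeed, if the closure of the union of a chain of submodules contains $\m^kM$, then some member $R$ of the chain satisfies $\m^kM\le R+\m^{k+1}M$ and hence contains $\m^kM$. So Zorn's lemma applies to the submodules that are not open. The just infinite quotients of the bimodule $\Lambda_H$ are algebras.

A profinite group is hereditarily just infinite if all its open subgroups are just infinite. The aim of this section is the following result.

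\begin{proposition}\label{crit} Let $G$ be a finitely generated hereditarily just infinite pro-$p$ group without non-abelian free subgroups. Assume that
\begin{itemize}
\item[$(*)$] for each $n$, every homomorphism from an open subgroup of $G$ to $GL_n(\Fp[[t]])$ has finite image.
\end{itemize}
Let $A$ be a just infinite quotient of $\Lambda_G$, and let $u_1,\dots,u_m$ be words such that $u_i^{-1}u_j$ is nowhere constant whenever $i\ne j$. Then the points $z$ for which $u_1(z),\dots,u_m(z)$ are linearly dependent over $\Fp$ in $A$ form a meagre subset of $G^2$.
\end{proposition}

For the rest of the section $G$ and $A$ are as in the proposition and $H$ denotes an open normal subgroup of $G$. The count in the first lemma is analogous to the bound on the relative commutant of a subfactor of finite index \cite{vj}. The use of bimodule maps to exploit a linear identity goes back to Martindale \cite{ma}.

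\begin{lemma}\label{hom} Let $M$ and $N$ be admissible $H$-bimodules, with $N$ just infinite. Then there are only finitely many homomorphisms $M\to N$.
\end{lemma}
\begin{proof} Suppose first that $M=N_0$ is an open submodule of $N$ and that there are infinitely many homomorphisms. Since $N/\m N_0$ is finite, two of them agree modulo $\m N_0$ on a finite set of left generators of $N_0$. Their difference is a nonzero homomorphism $\tau$ with $\tau(N_0)\le\m N_0$. Its image is open. Hence its kernel is not open, and so is zero. Since $\tau^k(N_0)\le\m^kN_0$, we can make $N_0$ a profinite $\Fp[[t]]$-module by letting $t$ act as $\tau$. This module is torsion-free and $N_0/tN_0$ is finite, so it is free of finite rank. The left action of $H$ commutes with $\tau$, and by $(*)$ it factors through a finite group. As $N_0$ is finitely generated on the left, it is finite, a contradiction.

Now let $M$ be arbitrary. Suppose that $M$ has $l$ generators on the left and $N$ has $r$ generators on the right. Let $\Phi\colon M\to N^k$ be a homomorphism whose image has finite codimension $c$. We claim that $k\le lr$. Take a finite quotient $\bar N$ of $N$, of dimension $e$, and let $\bar\Lambda$ be the algebra of operators induced by the left action of $\Lambda_H$ on $\bar N$. Such an operator is determined by its values on the right generators, so $\dim\bar\Lambda\le re$. The image of $M$ in $\bar N^k$ is an $l$-generated $\bar\Lambda$-module. Therefore $ke-c\le lre$. Since $e$ can be arbitrarily large, the claim follows.

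Choose such a $\Phi$ with $k\ge0$ maximal. Every homomorphism $\varphi\colon M\to N$ vanishes on $\ker\Phi$, for otherwise $\varphi(\ker\Phi)$ is open and $(\Phi,\varphi)$ has open image in $N^{k+1}$. Thus $\varphi$ comes from a homomorphism $\Phi(M)\to N$. Now $\Phi(M)$ contains $N_0^k$ for some open submodule $N_0$ of $N$. As $N$ has no nonzero finite submodules, a homomorphism $\Phi(M)\to N$ is determined by its restriction to $N_0^k$. By the first paragraph there are finitely many such restrictions.
\end{proof}

\begin{lemma}\label{count} The $H$-bimodule $A^m$ has only countably many submodules.
\end{lemma}
\begin{proof} The $H$-bimodule $A$ is admissible, so it has a just infinite quotient $A/R$. There are finitely many submodules $gRg'$ with $g,g'\in G$. Their intersection is an ideal of $A$ that is not open, so it is zero. Hence $A^m$ embeds in a finite direct sum $\bigoplus N_j$ of just infinite admissible $H$-bimodules.

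Let $X$ be a submodule of this sum. Choose a minimal set $J$ of indices such that $X$ projects injectively to $\bigoplus_{j\in J}N_j$. By minimality the image meets each of these summands nontrivially, and so it is open. Thus $X$ is the graph of a homomorphism from an open submodule of $\bigoplus_{j\in J}N_j$ to the sum of the other summands. There are countably many open submodules, and by Lemma \ref{hom} each admits finitely many such homomorphisms.
\end{proof}

Let $B$ be a quotient algebra of $\Lambda_H$. We regard the completed tensor product $B\ot B$ over $\Fp$ as an $H$-bimodule by the rule $g(a\otimes b)g'=ga\otimes bg'$. For $g\in H$ the map
$$s_g\colon a\otimes b\mapsto ag^{-1}\otimes gb$$
is an automorphism of this bimodule. For $y\in B$ let $(y)$ be the ideal generated by $y$, and let $e_y\colon B\ot B\to(y)$ be the epimorphism $a\otimes b\mapsto ayb$.

\begin{lemma}\label{tangent} Let $B$ be a just infinite quotient of $\Lambda_H$. There exist an open normal subgroup $H_0$ of $H$ and a submodule $K$ of $B\ot B$ such that
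\begin{itemize}
\item[(a)] $K$ is invariant under all $s_g$ with $g\in H$;
\item[(b)] $e_y(K)\le (y)^2$ whenever $y=\zeta-1$ with $\zeta\in H_0$;
\item[(c)] the bimodule $M=(B\ot B)/K$ is admissible.
\end{itemize}
\end{lemma}
\begin{proof} Some nontrivial word takes the value 1 on a non-empty open set $O\subseteq H^2$. So there are nonzero elements $h\in\Fp[F]$ such that $h(z)=0$ in $B$ for all $z\in O$. The powers of the augmentation ideal $\omega$ of $\Fp[F]$ intersect trivially, and we choose such an $h\in\omega^k\setminus\omega^{k+1}$ with $k$ minimal. Applying the augmentation $\varepsilon\colon B\to\Fp$ to $h(z)$ shows that $k\ge1$. Write
$$h=(x_1-1)h_1+(x_2-1)h_2.$$
One of the $h_j$, say $h_1$, lies outside $\omega^k$. By the choice of $k$ there is $z=(z_1,z_2)\in O$ with $h_1(z)\neq0$ in $B$.

Choose an open normal subgroup $H_0$ with $z_1H_0\times z_2H_0\subseteq O$. Let $\zeta\in H_0$ and $y=\zeta-1$. We have $z_1\zeta=z_1+z_1y$ and $(z_1\zeta)^{-1}\equiv z_1^{-1}-yz_1^{-1}$ modulo $(y)^2$. Hence
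$$0=h(z_1\zeta,z_2)-h(z_1,z_2)\equiv e_y(\theta)\pmod{(y)^2},$$
where $\theta\in B\otimes B$ does not depend on $\zeta$. Explicitly, $\theta$ is the value at $z$ of $\delta(h)$, where $\delta\colon\Fp[F]\to\Fp[F]\otimes\Fp[F]$ is the derivation with $\delta(x_1)=x_1\otimes1$ and $\delta(x_2)=0$. The Leibniz rule gives $(\varepsilon\otimes1)\theta=h_1(z)\ne0$.

Interchanging left and right, and shrinking $H_0$ if necessary, we find $\theta'$ with $(1\otimes\varepsilon)\theta'\ne0$ and $e_y(\theta')\in(y)^2$ for the same elements $y$. Let $K$ be the submodule generated by all $s_g\theta$ and $s_g\theta'$. Then (a) holds. So does (b), because $e_ys_g=e_{g^{-1}yg}$ and $H_0$ is normal in $H$.

Finally, $M/\m M\cong B/(\varepsilon\otimes1)K$. The closed subspace $(\varepsilon\otimes1)K$ contains $gh_1(z)b$ for all $g\in H$ and $b\in B$. It therefore contains a nonzero ideal of $B$, and so $M/\m M$ is finite. In the same way $\theta'$ shows that $M/M\m$ is finite.
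\end{proof}

The proposition will be proved by perturbing a relation so as to obtain a shorter one. A similar device is used in control theorems for ideals of completed group algebras \cite{ar}.

\begin{proof}[Proof of Proposition \ref{crit}] For the induction we need a weaker notion of dependence. Let $A_H$ be the image of $\Lambda_H$ in $A$. For $g=(g_1,\dots,g_m)\in G^m$ put
$$X_H(g)=A_Hg_1\oplus\dots\oplus A_Hg_m\le A^m.$$
This is an admissible $H$-bimodule that depends only on the cosets $Hg_i$. Call $g$ \emph{dependent} if, for some open normal subgroup $H$, the vector $g$ lies in a submodule of infinite codimension in $X_H(g)$. A linearly dependent tuple is dependent: take $H=G$ and the kernel of the corresponding epimorphism $A^m\to A$. So it is enough to show that the set
$$Z=\{z\in G^2: (u_1(z),\dots,u_m(z))\text{ is dependent}\}$$
is meagre. If $m=1$, then $Z$ is empty. Let $m\ge2$ and argue by induction.

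By Lemma \ref{count}, $Z$ is a countable union of closed sets, each obtained by specifying $H$, the cosets $Hu_i(z)$ and a submodule $R$ of infinite codimension. Suppose that one of these sets contains a non-empty open set $O$. By induction and Baire's theorem we can choose $z\in O$ such that no proper subtuple of $g=(u_1(z),\dots,u_m(z))$ is dependent. Enlarging $R$, we assume that $N=X_H(g)/R$ is just infinite.

Let $v_i\in N$ be the image of the element $g_i$ of the $i$th summand. Then
$$v_1+\dots+v_m=0,\qquad v_ih=(g_ihg_i^{-1})v_i\quad(h\in H).$$
Each $v_i$ is nonzero, since otherwise the tuple obtained by omitting $g_i$ would be dependent. Thus $\Lambda_Hv_i=v_i\Lambda_H$ is an open submodule of $N$.

Let $B$ be the quotient of $A_H$ that acts faithfully on $N$ on the left. If $b\in B$ and $bv_i=0$, then $bN\m^k=0$ for some $k$. The elements of $N$ annihilated by $\m^k$ on the right form a submodule. It is not open, because no power of $\m$ annihilates $N$ on the right, and so it is zero. Hence $b=0$. Thus $b\mapsto bv_i$ is injective. It takes ideals to submodules, so $B$ is just infinite. Since $H$ is just infinite and $B$ is infinite, $H$ embeds in $B$.

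Take $H_0$, $K$ and $M$ as in Lemma \ref{tangent}. For $i\ge2$ let $M_i$ be the bimodule $M$ with the right action twisted by the rule $(a\otimes b)\cdot h=a\otimes b(g_ihg_i^{-1})$. It is admissible, and the maps $s_h$ induce automorphisms of it. Let $P$ be the quotient of $M_2\oplus\dots\oplus M_m$ by the submodule generated by
$$\xi=(1\otimes1,\dots,1\otimes1).$$

We claim that $P$ is infinite. For $z'\in O$ write $u_i(z')=\zeta_ig_i$ with $\zeta_i\in H$, and put $y_i=\zeta_1^{-1}\zeta_i-1\in B$. By the choice of $O$ we have $\sum\zeta_iv_i=0$. Multiplying by $\zeta_1^{-1}$ and subtracting $\sum v_i=0$, we get
\begin{equation}\label{short} y_2v_2+\dots+y_mv_m=0.\end{equation}
Fix $n$. If $z'$ is close enough to $z$, then $\zeta_1^{-1}\zeta_i\in H_0$ and $y_i\in\m^nB$ for all $i$. As $u_1^{-1}u_2$ is nowhere constant, we can choose such a $z'$ with $y_2\neq0$. Then $Y=\sum_{i\ge2}(y_i)v_i$ is a nonzero submodule of $N$. It is infinite and admissible, so $\dim Y/\m^nY\ge n$ by Nakayama's lemma. Since $(y_i)^2v_i\le\m^nY$, Lemma \ref{tangent}(b) shows that the maps $a\otimes b\mapsto ay_ibv_i$ define an epimorphism
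$$M_2\oplus\dots\oplus M_m\to Y/\m^nY.$$
It annihilates $\xi$ by \eqref{short}. Thus $\dim P\ge n$ for every $n$, as claimed.

Let $N'$ be a just infinite quotient of $P$, let $\varphi_i\colon M_i\to N'$ be the natural maps, and put $v_i'=\varphi_i(1\otimes1)$. These elements generate $N'$, and $v_2'+\dots+v'_m=0$. By Lemma \ref{hom} there are finitely many homomorphisms $\varphi_is_h$ with $h\in H$. Therefore the continuous map
$$h\mapsto\varphi_is_h(1\otimes1)=h^{-1}v_i'(g_i^{-1}hg_i)$$
takes finitely many values and is constant near 1. So there is an open normal subgroup $H_1$ of $G$, contained in $H$, such that $v_i'h=(g_ihg_i^{-1})v_i'$ for all $h\in H_1$ and $i\ge2$. Consequently
$$(a_2g_2,\dots,a_mg_m)\mapsto a_2v_2'+\dots+a_mv_m'\qquad(a_i\in A_{H_1})$$
is a homomorphism of $H_1$-bimodules $X_{H_1}(g_2,\dots,g_m)\to N'$ that annihilates $(g_2,\dots,g_m)$. Its image is nonzero. The image is in fact infinite, because a finite $H_1$-submodule of $N'$ generates a finite $H$-submodule. Hence $(g_2,\dots,g_m)$ is dependent, contrary to the choice of $z$.
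\end{proof}

\section{The Lie algebra of a pro-$p$ group}

Here we collect the known facts by which nilpotency of a Lie algebra is turned into information about the group. Let $G$ be a finitely generated pro-$p$ group. Its dimension subgroups
$$D_i=\prod_{jp^k\ge i}\gamma_j(G)^{p^k}$$
form a base of open normal subgroups and satisfy $[D_i,D_j]\le D_{i+j}$ and $D_i^p\le D_{pi}$. In particular $D_i/D_{2i}$ is elementary abelian. The group commutator makes $\bigoplus D_i/D_{i+1}$ a graded Lie algebra over $\Fp$, and $L_p(G)$ denotes its subalgebra generated by $D_1/D_2$.

A pro-$p$ group $H$ is powerful if $H'\le H^p$ for odd $p$, or $H'\le H^4$ for $p=2$. The first assertion of the next lemma is the profinite form of the result used in \cite{rs}. For the second see \cite[Chapters 3 and 7]{ddms}.

\begin{lemma}[Lazard \cite{la}]\label{lazard} If $L_p(G)$ is nilpotent, then $G$ has an open powerful subgroup. Consequently $G$ embeds in $GL_n(\mathbb Z_p)$ for some $n$.
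\end{lemma}

\begin{lemma}\label{tits} Let $G$ be a finitely generated profinite FAb group without non-abelian free subgroups. If $G$ is linear over a field, then $G$ is finite.
\end{lemma}
\begin{proof} By the Tits alternative \cite{tits}, a dense finitely generated abstract subgroup of $G$ is virtually soluble. So $G$ has an open soluble subgroup. All terms of its derived series are open, since $G$ is FAb.
\end{proof}

\section{Proof of Theorem \ref{main3}}

Let $\mathcal C$ be the class of finitely generated prosoluble FAb groups without non-abelian free subgroups. It is closed under taking open subgroups and quotients. We must show that all its members are finite. We begin by quoting a theorem of Wilson (see \cite{wi,gr}, and also \cite{ab} for the last assertion).

\begin{theorem}\label{wilson} A just infinite profinite group either is a branch group or has an open subgroup that is a direct product of finitely many copies of a hereditarily just infinite group. A profinite branch group has a non-abelian free subgroup.
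\end{theorem}

\begin{lemma}\label{reduce} If $G\in\mathcal C$ is infinite, then some open subgroup of $G$ has a hereditarily just infinite quotient.
\end{lemma}
\begin{proof} Let $U$ be the closure of the union of a chain of normal subgroups of infinite index. If $U$ is open, then $U/U'$ is finite, so $U=NU'$ for some member $N$ of the chain. The prosoluble group $U/N$ is then perfect and hence trivial, a contradiction. By Zorn's lemma $G$ has a just infinite quotient, and Theorem \ref{wilson} applies.
\end{proof}

In the next lemma $G$ acts on its normal sections by conjugation on the left. The element $\alpha(z)$ is essentially a Fox derivative \cite{fox}.

\begin{lemma}\label{fox} Let $G\in\mathcal C$. There exist a non-empty open set $O\subseteq G^2$, an open normal subgroup $N$, words $u_1,\dots,u_m$ with $m\ge1$, and signs $\epsilon_i=\pm1$ such that
\begin{itemize}
\item[(a)] $u_i^{-1}u_j$ is nowhere constant whenever $i\ne j$;
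\item[(b)] for every $z\in O$ the element $\alpha(z)=\sum\epsilon_iu_i(z)$ annihilates every abelian section $D/E$, where $E\le D\le N$ are normal in $G$.
\end{itemize}
\end{lemma}
\begin{proof} Let $w=\ell_1\cdots\ell_n$ be a shortest nontrivial reduced word that is constant on some non-empty open set $O$. We can assume that $O$ is a coset of $N\times N$, where $N$ is open and normal. Choose a variable $x$ occurring in $w$ such that $(\ell_1,\ell_n)\neq(x^{-1},x)$. This is possible because a reduced word of the form $x^{-1}\cdots x$ involves both variables.

To each $k$ with $\ell_k=x$ assign the prefix $\ell_1\cdots\ell_k$ and the sign $+1$. To each $k$ with $\ell_k=x^{-1}$ assign $\ell_1\cdots\ell_{k-1}$ and the sign $-1$. Denote these prefixes and signs, in order, by $u_i$ and $\epsilon_i$. The $u_i$ are distinct since $w$ is reduced, and they do not include both $1$ and $w$. So for $i<j$ the word $u_i^{-1}u_j$ is nontrivial and shorter than $w$. This gives (a).

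Let $z\in O$ and $\zeta\in N$, and let $z'$ be obtained from $z$ by multiplying the $x$-coordinate by $\zeta$ on the right. Then
$$1=w(z')w(z)^{-1}=\prod_iu_i(z)\zeta^{\epsilon_i}u_i(z)^{-1},$$
which gives (b).
\end{proof}

\begin{proposition}\label{prop} Every pro-$p$ group in $\mathcal C$ is finite.
\end{proposition}
\begin{proof} Otherwise, by Lemma \ref{reduce}, there is a hereditarily just infinite pro-$p$ group $G\in\mathcal C$. It satisfies $(*)$ by Lemma \ref{tits}. In the notation of Lemma \ref{fox}, let $J$ be the ideal of $\Lambda_G$ generated by all $\alpha(z)$ with $z\in O$. If $J$ is not open, then $\Lambda_G/J$ has a just infinite quotient. In that quotient $u_1(z),\dots,u_m(z)$ are linearly dependent for all $z\in O$, contrary to Proposition \ref{crit}.

Thus $\m^k\le J$ for some $k$. Choose $i>k$ with $D_i\le N$. Since $J$ annihilates $D_i/D_{2i}$, we have
$$\gamma_{i+k}(G)\le[D_i,\underbrace{G,\dots,G}_k]\le D_{2i}\le D_{i+k+1}.$$
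Therefore $L_p(G)$ is nilpotent. By Lemmas \ref{lazard} and \ref{tits} the group $G$ is finite, a contradiction.
\end{proof}

In the next four lemmas $G$ is a hereditarily just infinite group in $\mathcal C$. It is not virtually abelian, so $C_G(N)=1$ for every open normal subgroup $N$. We write $h(X)$ for the Fitting height of a finite soluble group $X$. Modules are now finite-dimensional over a field, and the kernel of the action is open.

\begin{lemma}\label{height} Let $U$ be an open subgroup of $G$ and $k$ an integer. Then $U$ has only finitely many open normal subgroups $E$ with $h(U/E)\le k$.
\end{lemma}
\begin{proof} Since $U/U'$ is finite, the largest pronilpotent quotient of $U$ involves finitely many primes. By Proposition \ref{prop} it is finite. Repeating the argument, we see that all terms of the lower Fitting series of $U$ are open.
\end{proof}

We will use a theorem of Flavell, Guest and Guralnick \cite{fgg}: if $C$ is a conjugacy class of a finite soluble group, then some five members of $C$ generate a subgroup of the same Fitting height as $\langle C\rangle$.

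\begin{lemma}\label{rank} Let $U$ be an open subgroup of $G$, let $1\ne g\in U$, and let $c$ be an integer. Then $h(U/C_U(W))$ is bounded as $W$ ranges over the $U$-modules with $\dim(g-1)W\le c$.
\end{lemma}
\begin{proof} The normal closure of $g$ in $U$ is open, so it suffices to bound the Fitting height of its image in $GL(W)$. This equals $h(X)$ for some group $X$ generated by five conjugates of the image of $g$. We have $\dim[W,X]\le5c$, and the kernel of the action of $X$ on $[W,X]$ is abelian. By Zassenhaus's theorem the derived length of a soluble linear group is bounded in terms of its degree. Hence $h(X)$ is bounded in terms of $c$.
\end{proof}

\begin{lemma}\label{confined} Let $S$ be a finite subset of $G\setminus\{1\}$. There are only finitely many open subgroups of $G$ all of whose conjugates meet $S$.
\end{lemma}
\begin{proof} Let $\mathcal S$ be the set of these subgroups. It is closed under passing to larger subgroups. By K\"onig's lemma it is enough to show that $\mathcal S$ has no infinite descending chain, and that each $U\in\mathcal S$ has finitely many maximal subgroups in $\mathcal S$.

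Let $K$ be the intersection of an infinite descending chain in $\mathcal S$. It has infinite index, and all its conjugates meet $S$. So the closed sets $\{x\in G:g^x\in K\}$ with $g\in S$ cover $G$. One of them contains a coset $xN$ of an open normal subgroup. Then $K$ contains $[g^x,N]$, which is a nontrivial normal subgroup of $N$ and is therefore open. This is a contradiction.

Now let $K\in\mathcal S$ be maximal in $U$. The group induced by $U$ on the cosets of $K$ is soluble and primitive, so it is a group of affine transformations of a finite vector space $W$. Every point is fixed by an element of $S\cap U$. Hence some $g\in S\cap U$ fixes at least $|W|/|S|$ points, and so $|(g-1)W|\le|S|$. By Lemma \ref{rank} the affine group has bounded Fitting height. Lemma \ref{height} leaves finitely many possibilities for the core of $K$ in $U$, and hence for $K$.
\end{proof}

\begin{lemma}\label{kernels} Let $g_1=1,g_2,\dots,g_m$ be distinct elements of $G$, and let $\alpha=\sum\epsilon_ig_i$ with $\epsilon_i=\pm1$. Then only finitely many subgroups occur as $C_G(V)$, where $V$ is a finite irreducible $G$-module annihilated by $\alpha$.
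\end{lemma}
\begin{proof} Extend the scalars to the algebraic closure and replace $V$ by an irreducible constituent. The constituents are Galois conjugate, so this does not change $C_G(V)$. Now $V$ is induced from a primitive module $V_0$ of an open subgroup $K$. For $v\in xV_0$ the component of $\alpha v$ in $xV_0$ is the sum of those $\epsilon_ig_iv$ for which $g_i\in xKx^{-1}$. It follows that every conjugate of $K$ meets $\{g_2,\dots,g_m\}$. By Lemma \ref{confined} we can assume that $K$ is fixed.

It also follows that $\sum_{g_i\in K}\epsilon_ig_i$ annihilates $V_0$. Discarding the other terms, we assume that all $g_i$ lie in $K$. Since $C_G(V)$ is the core of $C_K(V_0)$, Lemma \ref{height} shows that it suffices to bound the Fitting height of $\bar K=K/C_K(V_0)$.

The abelian normal subgroups of $\bar K$ consist of scalars. We use the standard structure of such a group \cite[\S1]{mw}. For each prime $q$ put $Q=O_q(\bar K)$. Then $W=Q/Z(Q)$ is a vector space over $\mathbb F_q$, on which the commutator defines a non-degenerate alternating form. The intersection of the centralizers of these spaces is the Fitting subgroup of $\bar K$. In view of Lemma \ref{rank}, it is enough to show that for each $q$ there is $j\ge2$ with $\dim(g_j-1)W\le5m$.

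Suppose this fails for some $q$. We choose successively $w_2,\dots,w_m\in W$ such that all the vectors $w_j$ and $g_j^{-1}w_j$ are pairwise orthogonal and the differences $d_j=w_j-g_j^{-1}w_j$ are linearly independent. At the $j$th step, orthogonality to the earlier vectors imposes at most $4(m-2)$ linear conditions on $w_j$. On the subspace they define, the map $1-g_j^{-1}$ has rank at least 3 modulo $\langle d_2,\dots,d_{j-1}\rangle$. Take a 3-dimensional subspace on which this induced map is injective. By Chevalley's theorem it contains a nonzero vector $w_j$ orthogonal to $g_j^{-1}w_j$, as required.

Let $a_j\in Q$ be a preimage of $w_j$ and put $b_j=g_j^{-1}a_jg_j$. All these elements commute, so they have a common eigenvector $v\in V_0$, say $a_jv=\lambda_jv$ and $b_jv=\mu_jv$. The $d_j$ are independent and the form is non-degenerate. Hence, on replacing $v$ by $xv$ with $x\in Q$, we can multiply the ratios $\lambda_j/\mu_j$ by arbitrary $q$th roots of unity. So we can assume that $\lambda_j\ne\mu_j$ for all $j\ge2$. Since $a_jg_jv=\mu_jg_jv$, the operator $T=\prod_{j\ge2}(a_j-\mu_j)$ annihilates $g_2v,\dots,g_mv$ but not $v$. Thus $T\alpha v\ne0$, a contradiction.
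\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}] If the theorem is false, then by Lemma \ref{reduce} there is a hereditarily just infinite group $G\in\mathcal C$. Use the notation of Lemma \ref{fox}. By part (a) we can choose $z\in O$ such that the elements $u_i(z)$ are distinct. By part (b) the element $u_1(z)^{-1}\alpha(z)$ annihilates every chief factor $D/E$ of $G$ with $E$ open and $D\le N$. By Lemma \ref{kernels} there is an open normal subgroup $C\le N$ centralizing all these factors. Then $C$ is pronilpotent, and so it is finite by Lemma \ref{height}. This contradiction proves the theorem.
\end{proof}

\section{Main results}

To pass from prosoluble groups to arbitrary ones we need two consequences of the classification of finite simple groups. The first is due to G.~A.~Jones \cite{jo} and the second to Fumagalli, Leinen and Puglisi \cite{flp}.

\begin{theorem}\label{cfsg} Let $w$ be a nontrivial word.
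\begin{itemize}
\item[(a)] Only finitely many non-abelian finite simple groups satisfy the law $w$.
\item[(b)] There is $k=k(w)$ such that every finite group satisfying $w$ has a normal series of length at most $k$ in which each factor is either soluble or a direct product of non-abelian simple groups.
\end{itemize}
\end{theorem}

\begin{proposition}\label{profinite} A finitely generated profinite FAb group satisfying a law is finite.
\end{proposition}
\begin{proof} Let $G=G_0$ be such a group. Define $G_{2i+1}$ as the intersection of the open normal subgroups of $G_{2i}$ with soluble quotient. Define $G_{2i+2}$ as the intersection of the open normal subgroups of $G_{2i+1}$ with non-abelian simple quotient (or as $G_{2i+1}$ if there are none). All these subgroups are normal in $G$.

If $G_{2i}$ is open, then so is $G_{2i+1}$ by Theorem \ref{main3}. In that case $G_{2i+1}$ is finitely generated, and $G_{2i+2}$ is open by Theorem \ref{cfsg}(a). Thus every $G_j$ is open. By Theorem \ref{cfsg}(b) the subgroup $G_{2k}$ has trivial image in every finite quotient of $G$. Hence $G_{2k}=1$.
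\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}] The profinite completion of $G$ is infinite and finitely generated, and it satisfies the same law as $G$. By Proposition \ref{profinite} it has an open subgroup $U$ with infinite abelianization. The subgroup $G\cap U$ is dense in $U$, so its abelianization is infinite too. It has finite index in $G$ and is finitely generated. Therefore it maps onto $\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}] Suppose that groups $G_1,G_2,\dots$ satisfy the hypotheses and that their orders tend to infinity. Write $G_n=E/K_n$, where $E$ is the free profinite group of rank $d$. Let $E_k$ be the intersection of the open subgroups of index at most $k$ in $E$. Each $E_k$ is open. Passing to a subsequence, we can assume that $L_k=K_nE_k$ is the same for all $n\ge k$. Put $L=\bigcap L_k$ and $G=E/L$.

Every finite quotient of $G$ is a quotient of some $G_n$. Hence $G$ satisfies $w$, and $|H/H'|\le f(|G:H|)$ for every open subgroup $H$. By Proposition \ref{profinite} the group $G$ is finite, so $L_k=L$ for all large $k$.

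For large $n$ the group $L/K_n$ is a nontrivial subgroup of index $|G|$ in $G_n$. Take a simple quotient $L/T_n$ of it. If this quotient is abelian, its order is at most $f(|G|)$. Otherwise its order is bounded by Theorem \ref{cfsg}(a). So there is $k$ such that $L_k=L$ and $|E:T_n|\le k$ for all large $n$. But then $T_n\ge K_nE_k=L$ for all large $n$, a contradiction.
\end{proof}

\end{document}
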